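\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\U}{\mathcal U}
\newcommand{\D}{\mathcal D}
\newcommand{\Db}{\mathcal Db}
\newcommand{\M}{\mathcal M}
\newcommand{\G}{\mathcal G}
\newcommand{\Sol}{\operatorname{Sol}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\head}[1]{\medskip\noindent{\bf #1}}
\newcommand{\fin}{\hfill$\blacksquare$\medskip}

\begin{document}

\title{\bf Arbitrary real singularities and asymptotic expansions of oscillating integrals}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract}

\noindent We show that the orders of the poles of $\int_A f^\lambda\,\Box$ are the nilpotency orders of the monodromy on one explicit relative cycle $\Gamma(A)$ of the Milnor fibre. This holds for every real analytic germ $f$ and every semi-analytic chain $A$, with no assumption on the singularities. On $\R^n$ we give an optimal bound for the place where these orders are reached. We deduce that Arnold's singular index of a real analytic critical point is $0$ if the point is nondegenerate and at least $1/6$ otherwise. Its values below $1/2$ are exactly the numbers $\frac12-\frac1h$, with $h\ge2$ an integer.

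\head{Contents}
\begin{enumerate}
\item Introduction.
\item The Mellin transform along a real chain.
\item Relative homology and the cycle $\Gamma(A)$.
\item The order of the poles.
\item The case of a smooth ambient space.
\item The case $A=\R^n$.
\item Appendix.
\end{enumerate}

\section{Introduction}

In [B.03], Barlet describes the terms which occur in the expansion of an oscillating integral $\int_A e^{i\tau f}\varphi$ by means of a cycle $\Gamma(A)$ in the Milnor fibre of the complexified phase. His result extends [J.91], [B.M.02] and [B.02]. It assumes that the real ambient space and the real phase have isolated singularities, that the complex singular locus of the space lies in $f^{-1}(0)$, and that the smooth part of the real space is orientable. It determines the exponents only modulo the integers. For non-isolated singularities, a sufficient condition for the existence of poles is given in [B.Ma.93], and an almost isolated case is studied in [B.99].

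Theorem 1 removes all these assumptions, and allows $A$ to have boundary outside $f^{-1}(0)$. It treats the eigenvalue $1$ together with the others. Theorem 2 bounds the integer shift when the ambient space is smooth, and the bound is attained for all values of the parameters.

Theorem 3 concerns integration over the whole of $\R^n$. A reader interested only in stationary phase can go directly to its statement in Section 6. Palamodov [P.86] conjectured, and Jeddi [J.02] proved, that at a real analytic critical point some amplitude gives an integral which is not rapidly decreasing. We prove that some amplitude gives decay no faster than $\tau^{-n/2}$, and no faster than the Airy rate $\tau^{-n/2+1/6}$ if the point is degenerate. We also find all possible rates faster than $\tau^{-(n-1)/2}$. They are the rates which Arnold [Ar.73] found for the simple singularities.

The complex counterparts are better known. The non-negativity of the \emph{complex} singular index comes from the work of Varchenko and Steenbrink on the spectrum; see [A.G.V.88, Part III]. The poles of $|f|^{2\lambda}$ on a complex manifold are related to monodromy in [B.86] and [Sa.02], and to the Hodge filtration in [D.L.Y.24]. These results do not give lower bounds for real integrals, because the real cycle may annihilate the leading complex terms. For a recent discussion of the real index, see [Ki.S.25]. To our knowledge the three theorems below are new.

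Several ideas are borrowed. The cycle $\Gamma(A)$ is Barlet's. The use of Kashiwara's theorem on distribution solutions is modelled on Sabbah's treatment of the complex case [Sa.02]. The truncated powers $f^\lambda$ come from Beilinson's construction of nearby cycles [B.B.93]. Locating poles by the Hodge filtration follows Varchenko, Loeser and [D.L.Y.24], and the passage from a real integral to periods is Malgrange's [M.74]. What we add is an interpretation of $\Gamma(A)$ as an obstruction to extending a distribution, the use of its reality and rationality, and a Phragm\'en--Lindel\"of argument which singles out the nondegenerate points.

\section{The Mellin transform along a real chain}

Let $f$ be a real analytic germ at the origin of $\R^N$ with $f(0)=0$. We use the same letter for its complexification. Let $A$ be a germ of semi-analytic chain of dimension $n\ge1$, that is, a finite complex linear combination of oriented semi-analytic submanifolds of dimension $n$. (Our $n$ is the $n+1$ of [B.03].) We discard the pieces on which $f$ vanishes identically. We can then choose:
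\begin{itemize}
\item[a)] an analytic germ $X\subset\C^N$ of pure dimension $n$, stable under conjugation and containing $A$, on no component of which $f$ vanishes identically;
\item[b)] a real analytic germ $g\ge0$, vanishing identically on no component of $X$, such that $X^\circ=X\cap\{fg\ne0\}$ is smooth and $A$ has no boundary in $X^\circ$.
\end{itemize}
Put $Z=X\cap g^{-1}(0)$. These are choices, not hypotheses. In the situation of [B.03] one can take $g=1$ and $Z=\emptyset$.

As in [B.03], we put $f^\lambda=|f|^\lambda$ where $f>0$ and $f^\lambda=e^{-i\pi\lambda}|f|^\lambda$ where $f<0$. Let $B$ be the open real ball of small radius $\varepsilon$, and let $\Box$ run over the test $n$-forms on $B$. By resolution of singularities [A.70], the current $\int_Af^\lambda\,\Box$ is meromorphic in $\lambda$. Its poles have order at most $n$ and lie in $-\frac1b\N^*$ for some integer $b$.

For a rational number $u\in(0,1]$, let $k(u)$ be the largest order of a pole at the points $-u-\nu$, $\nu\in\N$. Multiplying $\Box$ by $f$ shows that the order at $-u-\nu$ is non-decreasing in $\nu$. When $k(u)\ge1$, we define:
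\begin{itemize}
\item $\nu(u)$, the first $\nu$ for which the order is $k(u)$;
\item $\Sigma(u)$, the closure in $B$ of the union of the supports of the coefficients of $(\lambda+u+\nu)^{-k(u)}$, $\nu\in\N$;
\item $r(u)=\dim\Sigma(u)$. We shall see that $\Sigma(u)$ is subanalytic.
\end{itemize}

The link with oscillating integrals is the formula
$$\int_0^\infty\tau^{-\lambda-1}e^{-i\tau s}\,d\tau=\Gamma(-\lambda)e^{i\pi\lambda/2}s^\lambda\qquad(-1<\re\lambda<0,\ s\in\R^*).$$
It gives the usual dictionary. There is a pole of order $k$ at $-\alpha<0$ if and only if $\tau^{-\alpha}(\log\tau)^{k-1}$ is the highest term with exponent $\alpha$ in the expansion of $\int_Ae^{-i\tau f}\Box$ as $\tau\to+\infty$. The two leading coefficients are then proportional. For real $A$, conjugation gives the same statement for $e^{i\tau f}$.

\section{Relative homology and the cycle $\Gamma(A)$}

Take $0<s_0<\delta\ll\eta\ll\varepsilon\ll1$, and put
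\begin{gather*}
K=\overline B,\qquad K_0=K\cap X\cap f^{-1}(0),\qquad \Lambda=K_0\cap\partial K,\\
Y=\{z\in X:\ |z|<2\varepsilon,\ |f(z)|<\delta\},\qquad
\U=\{z\in Y:\ \operatorname{dist}(z,\partial K)<\eta\}.
\end{gather*}
We use two standard consequences of stratification theory.

First, $f$ is a locally trivial fibration of $Y^*=Y\setminus f^{-1}(0)$ over the punctured disc, compatible with $\U$ and $Z$ [L\^e.77]. Its fibre is $F=Y\cap f^{-1}(s_0)$.

Second, if $P$ is constructible for a subanalytic stratification fixed in advance, then the restrictions
\begin{equation}\label{shrink}
R\Gamma(Y,P)\to R\Gamma(K_0,P),\qquad R\Gamma(\U,P)\to R\Gamma(\Lambda,P)
\end{equation}
are isomorphisms. For the first, both sides are the stalk at $0$. For the second, one shrinks $\delta$ and then $\eta$ to zero [K.S.90, \S8.4].

Put
$$H_q=H_q\bigl(F,\,F\cap(\U\cup Z);\,\C\bigr).$$
This space is finite dimensional. It is also the relative homology of the infinite cyclic covering of $Y^*$ on which $\log f$ is defined. The monodromy $T$ is the covering transformation $\log f\mapsto\log f+2i\pi$. Its eigenvalues are roots of unity, by the monodromy theorem.

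Orient the two slices $A\cap K\cap f^{-1}(\pm s_0)$ as parts of the boundary of $A\cap\{|f|\le s_0\}$. Carry the slice over $-s_0$ to $F$ along the lower half circle, and add it to the slice over $s_0$. The result is a class
$$\Gamma(A)\in H_{n-1}.$$
In the situation of [B.03] it is Barlet's class. We write $\Gamma(A)_u$ for its component in the generalized eigenspace of $T$ for $\zeta=e^{-2i\pi u}$.

Fix $u$, and for $m\ge1$ put
$$R_m=\C[\lambda]/(\lambda+u)^m=\C[T,T^{-1}]/(T-\zeta)^m,\qquad T=e^{2i\pi\lambda}.$$
In this ring $T-\zeta$ is $\lambda+u$ times a unit. The functor $E^\vee=\operatorname{Hom}_{R_m}(E,R_m)$ is exact. It is identified with the $\C$-dual by taking the coefficient of $(\lambda+u)^{m-1}$.

Let $L_m$ be the local system on $X^\circ$ spanned over $R_m$ by the branches of $f^{-\lambda}$. Extend $L_m[n]$ by zero across $Z$, and then by derived direct image across $f^{-1}(0)$. This gives a perverse sheaf $P_m$. For an open set $B'\subset B$ put
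$$\Sol_m(B')=H^0_c(B',P_m)^\vee .$$
Let $B^*=B\setminus f^{-1}(0)$. Then $\Sol_m(B^*)$ is the module of locally finite $n$-cycles of $X^\circ\cap B$ with coefficients in the branches of $f^\lambda$. It contains $[A]=A\otimes f^\lambda$.

\head{Proposition 1.} {\it
\begin{itemize}
\item[a)] The element $(\lambda+u)^k[A]$ extends to $\Sol_m(B)$ for every $m$ if and only if $(T-\zeta)^k\Gamma(A)_u=0$.
\item[b)] There is an integer $c$, independent of $m$, such that the kernel of $\Sol_m(B)\to\Sol_m(B^*)$ is killed by $(\lambda+u)^c$.
\end{itemize}}

\head{Proof.} Let $\mathbb H_q$ be the homology of $\bigl(Y^*,Y^*\cap(\U\cup Z)\bigr)$ with coefficients in $L_m^\vee$. By (\ref{shrink}) and the definition of $P_m$,
$$H_c^{-q}(B\cap f^{-1}(0),P_m)^\vee=H^{-q}(K_0,\Lambda;P_m)^\vee=\mathbb H_{n-q}.$$
The exact sequence of the open set $B^*\subset B$ therefore dualizes to
$$\mathbb H_n\longrightarrow\Sol_m(B)\longrightarrow\Sol_m(B^*)\xrightarrow{\ \partial\ }\mathbb H_{n-1}.$$
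Up to sign, $\partial$ sends a cycle to the boundary of its part in $\{|f|\ge s_0\}$.

The chains defining $\mathbb H_q$ are those of the cyclic covering, tensored with $R_m$ over the principal ideal domain $\C[T,T^{-1}]$. Hence there is an exact sequence
$$0\to H_q\otimes R_m\to\mathbb H_q\to\operatorname{Tor}_1(H_{q-1},R_m)\to0 .$$
Our branch of $f^\lambda$ has $\arg f\in\{0,-\pi\}$, so $\partial[A]=\pm\Gamma(A)\otimes1$. The module $H_{n-1}\otimes R_m$ is a quotient of the generalized eigenspace for $\zeta$, and equals it for large $m$. This proves a). For b), take $c=\dim H_n+\dim H_{n-1}$.\fin

\section{The order of the poles}

\head{Theorem 1.} {\it For every real analytic germ $f$, every semi-analytic chain $A$ and every rational $u\in(0,1]$, the integer $k(u)$ is the least $k\ge0$ such that
$$(T-e^{-2i\pi u})^k\,\Gamma(A)_u=0\quad\text{in }H_{n-1}.$$}

\head{Remarks.}
\begin{itemize}
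\item[1)] By linearity in $A$, the class $\Gamma(A)_u$ and the polar parts along $-u-\N$ determine each other. We do not need the differential forms used in the residue formulas of [B.03].
\item[2)] Under the hypotheses of [B.03], the map $H_{n-1}(F)\to H_{n-1}$ is injective. It sends the variation of $\Gamma(A)$ to $(T-1)\Gamma(A)$, and it sends the compact cycle $\widehat\Gamma(A)$, when that exists, to $\Gamma(A)$. So Theorem 1 contains the corollaries of Theorems 1, 1 bis and 2 of that paper.
\end{itemize}

\head{Corollary.} {\it The current $\int_Af^\lambda\,\Box$ is entire if and only if $\Gamma(A)=0$. If $A$ has rational coefficients, then $k(u)$ depends only on the denominator of $u$.}

\medskip
The proof uses two facts. Let $\D$ be the sheaf of holomorphic differential operators on $\C^N$. Let $\Db$ be the right $\D$-module of distributions on $\R^N$, regarded as linear forms on test functions.

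The first fact is Kashiwara's theorem [K.84]: a regular holonomic module has the same solution complex in distributions as in hyperfunctions. Combined with Verdier duality it takes the following form. For a regular holonomic right module $\M$ and an open set $B'\subset B$,
\begin{equation}\label{kash}
\operatorname{Hom}_\D(\M|_{B'},\Db)\simeq H^0_c(B',\operatorname{DR}\M)^*,
\end{equation}
naturally in $\M$ and $B'$. The sheaf of these solutions is $\R$-constructible. For a flat bundle on a smooth submanifold, (\ref{kash}) sends integration over a real form of the submanifold to the class of that cycle, up to a universal constant which we absorb.

The second fact is proved in the Appendix.

\head{Lemma.} {\it There is a regular holonomic right module $\mathcal N$, on which $f$ acts bijectively, generated over $\D[1/f]$ by sections $[dz_I]$ with $|I|=n$, and having these properties.
\begin{itemize}
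\item[a)] The regular holonomic module $\M_m=\mathcal N\otimes R_mf^\lambda$ has de Rham complex $P_m$.
\item[b)] The rule
$$[dz_I]f^{\lambda-\nu}\longmapsto\Bigl(\varphi\mapsto\int_Af^{\lambda-\nu}\varphi\,dx_I\Bigr)$$
defines a $\D[\lambda]$-linear map $\Phi$ from $\mathcal N[\lambda]f^\lambda$ to meromorphic families of distributions.
\end{itemize}
On $X^\circ$, the module $\mathcal N$ is the direct image of the sheaf of holomorphic $n$-forms.}

\head{Proof of Theorem 1.} By (\ref{kash}), $\Sol_m(B')$ is the module of $\D\otimes R_m$-linear maps $\M_m\to\Db\otimes R_m$ over $B'$. Let $p=k(u)$, and let $q$ be the nilpotency order in the statement.

The sections $[dz_I]f^{\lambda-\nu}$ generate $\mathcal N[\lambda]f^\lambda$ over $\D[\lambda]$. So the largest order of a pole at $-u$ in the image of $\Phi$ is $p$, and
$$\Phi_m=(\lambda+u)^p\,\Phi \bmod (\lambda+u)^m$$
belongs to $\Sol_m(B)$. An element of $\Sol_m(B^*)$ is determined by its restriction to $X^\circ$. Hence $\Phi_m$ restricts on $B^*$ to $(\lambda+u)^p[A]$. Proposition 1 a) gives $q\le p$.

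Suppose that $q<p$, and take $m>c$. By Proposition 1 a), $(\lambda+u)^q[A]$ has an extension $\Psi\in\Sol_m(B)$. The difference $\Phi_m-(\lambda+u)^{p-q}\Psi$ vanishes on $B^*$, so it is killed by $(\lambda+u)^c$. Since $m>c$, its values are divisible by $\lambda+u$. The values of $\Phi_m$ are then also divisible by $\lambda+u$. This says that all the poles have order less than $p$, a contradiction.\fin

\head{Proof of the Corollary.} The first assertion is immediate. For the second, $T$ and $\Gamma(A)$ are defined over $\mathbb Q$. The automorphisms of $\C$ therefore permute the spectral components of $\Gamma(A)$ and preserve their nilpotency orders. They act transitively on the roots of unity of a given order.\fin

\section{The case of a smooth ambient space}

In this section $X=\C^n$, $g=1$, and $A$ is a linear combination of connected components of $B\setminus f^{-1}(0)$. Put $u'=1-u$ if $u<1$, and $u'=1$ if $u=1$.

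\head{Theorem 2.} {\it Suppose that $k=k(u)\ge1$, and let $r=r(u)$. Then
$$\nu(u)\le n-k-r .$$
If the coefficients of $A$ are real, then $k(u')=k$ and
$$\nu(u)+\nu(u')\le n-k-r .$$}

\head{Remark.} Both bounds are attained whenever $m=n-k-r\ge0$. Take $A=\R^n$ and
$$f=x_1^{d_1}+\dots+x_m^{d_m}+(y_1\cdots y_k)^2,$$
with $r$ further variables which do not occur in $f$. Choose the $d_i$ odd and pairwise coprime, with $\theta=\sum1/d_i<1/2$.

The exponents of $x^d$, for odd $d$, are the numbers $j/d$ with $d\nmid j$. The last summand has poles of order $k$ at $-\frac12-\N$, whose leading coefficients are supported at $y=0$. The expansions multiply. For $u=\frac12-\theta$, coprimality gives $\nu(u)=m$ and $\nu(u')=0$.

\medskip
We recall what we need from Saito's theory [S.88], [S.90]. Let $\omega$ be the sheaf of holomorphic $n$-forms, and let $\M(u)=\omega[1/f]f^{-u}$. This is the module $\M_1$ of Section 4. It is a summand of the rational mixed Hodge module obtained by direct image from a cyclic covering $w^b=f$ of $\{f\ne0\}$. So it has a weight filtration $W$ and a Hodge filtration $\mathsf F$. We index them so that $\M(u)=W_n$ and $\M(u)=\mathsf F_0$ outside $f^{-1}(0)$, and $\mathsf F_{-1}=0$.
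\begin{itemize}
\item[(H1)] Each $\operatorname{gr}^W_w\M(u)$ is a direct sum of modules with strict support. A summand with support $S$ of dimension $d$ is given, outside a nowhere dense analytic subset of $S$, by a complex variation of Hodge structure $V=\bigoplus V^{a,b}$ of weight $a+b=w-d$. The sections of the $a$-th Hodge bundle $\mathcal F^aV$ lie in $\mathsf F_{n-d-a}$. Conjugation of the coefficients exchanges the perverse sheaves of $\M(u)$ and $\M(u')$, respects $W$, and turns type $(a,b)$ into type $(b,a)$.
\item[(H2)] $\mathsf F_p\M(u)\subset\omega f^{-u-p}$. Indeed, at a general point of $f^{-1}(0)$ we have $f=x^e$, and $\mathsf F_p$ is generated by $x^{-\beta-p}dz$, where $\beta\in(0,1]$ is congruent to $eu$ modulo $\mathbb Z$. As $\beta+p\le e(u+p)$, the inclusion holds in codimension one, hence everywhere.
\item[(H3)] The weight filtration is the Jantzen filtration; see [S.90, \S2.11], [B.B.93] and [D.V.22]. Explicitly, localize $\C[\lambda]$ at $-u$ and take a large integer $q$. Then every local section of $W_{n+l}\M(u)$, $l\ge0$, is the value at $\lambda=-u$ of a section $v$ of $\omega[1/f][\lambda]f^\lambda$ such that $(\lambda+u)^lv\in(f^{\lambda+q}dz)\,\D[\lambda]$.
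\end{itemize}

\head{Proof of Theorem 2.} Let $\rho_u:\M(u)\to\Db$ be the value of $(\lambda+u)^k\Phi$ at $\lambda=-u$. Its support is $\Sigma(u)$, which is subanalytic because the solution sheaf is constructible. The pole at $-u-p$ has order $k$ exactly when $\rho_u$ is nonzero on $\omega f^{-u-p}$.

The family $\Phi(f^{\lambda+q}dz)$ is holomorphic at $-u$. So (H3) gives
\begin{equation}\label{weight}
\rho_u(W_{n+k-1})=0 .
\end{equation}

There is also a topological description of $\rho_u$. By Proposition 1 b), it is, up to a nonzero scalar, the reduction modulo $T-\zeta$ of \emph{any} extension of $(T-\zeta)^k[A]$ to $\Sol_m(B)$, provided that $m>c$. This description commutes with conjugation of the coefficients. Thus, if $A$ is real, we have $k(u')=k$ by Theorem 1, and under (\ref{kash})
\begin{equation}\label{conj}
\rho_{u'}\text{ is a nonzero multiple of }\overline{\rho_u}.
\end{equation}

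Remove from $B$ those supports in (H1) whose complex dimension is less than $r$. Their real parts have dimension less than $r$, so the remaining open set $B'$ meets $\Sigma(u)$. Let $w$ be the least integer such that $\rho_u$ is nonzero on $W_w$ over $B'$. By (\ref{weight}), $w\ge n+k$. Over $B'$, $\rho_u$ induces a nonzero solution of some summand $\mathcal Q$ of $\operatorname{gr}^W_w$. The strict support $S$ of $\mathcal Q$ has dimension $d\ge r$.

Near no point of its support can this solution be supported in a nowhere dense analytic subset of $S$. Otherwise, since distributions have locally finite order, its image would be a nonzero quotient of $\mathcal Q$ supported in such a subset, contrary to strict support.

We can therefore choose a point $x$ of the support at which $S$ is smooth and $\mathcal Q$ is given by a variation $V$. The same argument, applied to the intersection of $S$ with its conjugate, shows that $S$ is stable under conjugation near $x$. There the solution consists in applying a nonzero flat linear form $\ell$ on $V$ and integrating over $S\cap\R^n$.

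Choose $(a,b)$ such that $\ell$ is nonzero on $V_x^{a,b}$. Then the solution is nonzero on $\mathsf F_{n-d-a}\mathcal Q$. Lifting to $\M(u)$ and using (H2), we get
$$\nu(u)\le n-d-a .$$
The conjugate summand of $\operatorname{gr}^W_w\M(u')$ has a nonzero component of type $(b,a)$. Since $\mathsf F_{-1}=0$, this forces $n-d-b\ge0$. If $A$ is real, then by (\ref{conj}) the preceding argument applies to $\rho_{u'}$ and $\bar\ell$, and gives $\nu(u')\le n-d-b$. Both assertions now follow from
$$(n-d-a)+(n-d-b)=2n-d-w\le n-k-r.$$
\fin

\section{The case $A=\R^n$}

Let $f$ be a non-constant real analytic germ on $(\R^n,0)$ with $f(0)=0$ and $df(0)=0$. Let $\sigma_B$ be the least $\alpha$ such that a term $\tau^{-\alpha}(\log\tau)^j$ occurs in the expansion of $\int e^{i\tau f}\varphi\,dx$ for some $\varphi\in C_c^\infty(B)$. Let $\sigma(f)$ be the limit of $\sigma_B$ as $B$ shrinks. In the terminology of [A.G.V.88], $-\sigma(f)$ is the oscillation index and
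$$\beta(f)=\frac n2-\sigma(f)$$
is the singular index.

\head{Theorem 3.} {\it Either $\sigma(f)\le\frac{n-1}2$, or
$$\sigma(f)=\frac{n-1}2+\frac1h\qquad\text{for an integer }h\ge2 .$$
In the second case, $0$ is an isolated real critical point and the expansions near $0$ contain no logarithms. Moreover $h=2$ if and only if the critical point is nondegenerate.}

\head{Corollary.} {\it The singular index is $0$ at a nondegenerate critical point and at least $1/6$ at every other real analytic critical point. In each dimension, its values below $1/2$ are exactly the numbers $\frac12-\frac1h$, with $h\ge2$ an integer.}

\head{Remark.} For a simple singularity, $h$ is the Coxeter number [Ar.73]. We do not prove that $\beta(f)<1/2$ forces $f$ to be simple, and we leave this question open.

\medskip
We need two propositions. In view of Theorem 1, the first is Jeddi's theorem [J.02]. We include a proof, since it is now short.

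\head{Proposition 2.} {\it $\Gamma(\R^n)\ne0$.}

\head{Proof.} Suppose that $\Gamma(\R^n)=0$, and put $K_1=K\cap\{|f|\le s_0\}$. Then there is a chain $G$ in $Y$, lying over the lower half circle of radius $s_0$, such that $\partial(K_1-G)$ lies in $\U_-=\U\cap\{\im f\le0\}$. By (\ref{shrink}), $\U_-$ has the homology of $\Lambda$, and $\dim\Lambda\le n-2$. So $\partial(K_1-G)=\partial G'$ with $G'$ in $\U_-$. The chain
$$C=(K-K_1)+G+G'$$
has the same boundary as $K$.

Put $\psi=f-i\kappa\sum z_j^2$ with $\kappa>0$ small. On $K-K_1$ and on $G$, the values of $f$ are at distance at least $s_0$ from the ray $i[0,\infty)$. On $G'$ we have $\im\psi<0$. So $\psi(C)$ avoids that ray, and
$$J(t)=\int_C\frac{dz}{t+i\psi}$$
is holomorphic near $[0,\infty)$. For large $t$, Stokes' formula allows us to replace $C$ by $K$. By analytic continuation, for all $t>0$,
$$J(t)=\int_0^\infty e^{-t\tau}I(\tau)\,d\tau,\qquad I(\tau)=\int_Ke^{-i\tau f-\kappa\tau|x|^2}dx .$$
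Since $df(0)=0$, the substitution $x=y/\sqrt\tau$ and dominated convergence show that $\tau^{n/2}I(\tau)$ tends to a nonzero Gaussian integral. Hence $J^{(n)}(t)$ is unbounded as $t\to0^+$, a contradiction.\fin

\head{Proposition 3.} {\it Suppose that $0$ is an isolated real critical point and that, as distributions near $0$,
$$e^{i\tau f}\sim\sum_{k\ge0}D_k\,\tau^{-n/2-k},\qquad D_0\ne0 .$$
Then the critical point is nondegenerate.}

\head{Proof.} Adding the square of a new variable if necessary, we assume $n\ge2$. The $D_k$ are supported at $0$. We shall prove that
\begin{equation}\label{orderbound}
\ord D_k\le2k+n .
\end{equation}
This implies the proposition. Indeed, if the Hessian is degenerate, we can choose linear coordinates in which $\partial_1f$ vanishes to second order. Differentiating the expansion gives $\partial_1D_k=i(\partial_1f)D_{k+1}$. If $D_k\ne0$, it follows that $D_{k+1}\ne0$ and $\ord D_{k+1}\ge\ord D_k+3$. So $\ord D_k\ge3k$, which contradicts (\ref{orderbound}) for $k>n$.

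\medskip\noindent{\it a) Passage to periods.} Fix $\varepsilon$ and $Y$ as in Section 3. For a sufficiently small closed real ball $K'$ and small $\theta>0$, the chain
$$C=\{x+i\theta\nabla f(x):x\in K'\}$$
lies in $Y$, and Taylor's formula gives
\begin{equation}\label{imf}
\im f(x+i\theta\nabla f(x))\ge\tfrac12\theta|\nabla f(x)|^2 .
\end{equation}
Choose $0<c<\delta/2$ such that $\im f\ge c$ on $\partial C$.

The set $Y\cap\{\im f\ge c\}$ retracts onto the fibre over $ic$. So $\partial C$ is homologous in this set to a cycle $\gamma(ic)$ of that fibre. This cycle bounds a subanalytic chain $\Delta$ in the acyclic set $Y\cap f^{-1}(i[0,c])$. The slices $\gamma(s)$ of $\Delta$ form a horizontal family.

Let $\phi$ be holomorphic on $\{|z|<2\varepsilon\}$, with finite supremum $\|\phi\|$. Stokes' formula and Fubini's theorem on $\Delta$ give, as in [M.74],
\begin{equation}\label{period}
\int_Ce^{i\tau f}\phi\,dz=\int_0^{ic}e^{i\tau s}p_\phi(s)\,ds+O(e^{-c\tau}\|\phi\|),\qquad p_\phi(s)=\int_{\gamma(s)}\frac{\phi\,dz}{df}.
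\end{equation}
The integral in $s$ converges absolutely. By the regularity of the Gauss--Manin connection, which holds for arbitrary singularities, $p_\phi$ is a finite sum of terms $s^{\alpha-1}(\log s)^j$ times functions holomorphic on $|s|<\delta$. Integrability allows us to take $\alpha>0$.

The left side of (\ref{period}) has the expansion $\sum D_k(\phi)\tau^{-n/2-k}$. To see this, replace $\theta$ by $\theta\chi(x)$, where $0\le\chi\le1$ vanishes near $0$ and equals $1$ near $\partial K'$. This does not change the integral. Away from $0$, the phase now has positive imaginary part or nonzero differential at each point, so that region contributes $O(\tau^{-\infty})$ [H\"o.90, Theorem 7.7.1].

Comparing the two expansions, we obtain
$$i\,p_\phi(iy)=\sum_{k\ge0}\frac{D_k(\phi)}{\Gamma(n/2+k)}\,y^{n/2+k-1}\qquad(0<y<\delta).$$
On the circle $|s|=2c$, traversed once, $|p_\phi(s)|$ is at most a constant times $\|\phi\|$. Cauchy's inequalities give
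\begin{equation}\label{gevrey}
|D_k(\phi)|\le M\,\|\phi\|\,\Gamma(n/2+k)\,(2c)^{-k}.
\end{equation}

\medskip\noindent{\it b) An entire function.} Fix $a>0$ and a real linear form $\ell$ of norm $1$. In (\ref{period}) take $\phi=e^{i\xi\ell}$ and $\tau=a\xi^2$, with $\xi$ real and $|\xi|\ge1$. By (\ref{imf}), on $C$ we have
$$|e^{i\tau f}\phi|\le\exp\bigl(-\tfrac12a\xi^2\theta|\nabla f|^2+|\xi|\theta|\nabla f|\bigr)\le e^{\theta/2a}.$$
The error term is $O(e^{-ca\xi^2+2\varepsilon|\xi|})$. Therefore
\begin{equation}\label{bounded}
\int_0^ce^{-\tau y}y^{n/2-1}\Theta\,dy=O(1),\qquad
\Theta=\sum_{k,j\ge0}\frac{D_k(\ell^j)}{\Gamma(n/2+k)}\,y^k\,\frac{(i\xi)^j}{j!}.
\end{equation}

Write $\Theta=\Theta_++\Theta_-$, where $\Theta_+$ collects the terms with $j\ge2k$. By (\ref{gevrey}), the general term is at most $M2^{-k}(y/c)^k(2\varepsilon|\xi|)^j/j!$ in modulus. We have $(y/c)^k\le(y/c)^{j/2}$ when $y\le c$ and $j<2k$, and also when $y\ge c$ and $j\ge2k$. Hence both $\Theta_-$ on $(0,c]$ and $\Theta_+$ on $[c,\infty)$ are bounded by $2M\exp(2\varepsilon|\xi|\sqrt{y/c})$. Moreover
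$$\int_0^\infty e^{-a\xi^2y+2\varepsilon|\xi|\sqrt{y/c}}\,y^{n/2-1}dy=O(|\xi|^{-n}).$$
So in (\ref{bounded}) we may replace $\Theta$ by $\Theta_+$ and integrate to infinity. Termwise integration gives $\tau^{-n/2}E_a(\xi)=O(1)$, where
$$E_a(\xi)=\sum_{m\ge0}(i\xi)^m\sum_{k\ge0}\frac{D_k(\ell^{2k+m})}{(2k+m)!}\Bigl(-\frac1a\Bigr)^k .$$
This step is justified by absolute convergence. Indeed, by (\ref{gevrey}) and $(2k+m)!\ge(2k)!\,m!$, the inner sum is absolutely bounded by
$$M\,\frac{(2\varepsilon)^m}{m!}\sum_{k\ge0}\frac{\Gamma(n/2+k)}{(2k)!}\Bigl(\frac{2\varepsilon^2}{ca}\Bigr)^k,$$
and the last series converges.

\medskip\noindent{\it c) Conclusion.} The last estimate shows that $E_a$ is entire of exponential type at most $2\varepsilon$. But $E_a$ does not depend on $\varepsilon$, which can be taken arbitrarily small. So $E_a$ has type zero, and it is $O(|\xi|^n)$ on the real axis. By the Phragm\'en--Lindel\"of theorem it is a polynomial of degree at most $n$.

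For $m>n$, the inner sum is thus an entire function of $1/a$ which vanishes for all $a>0$. Hence $D_k(\ell^j)=0$ for $j>2k+n$. The powers $\ell^j$ span the homogeneous polynomials of degree $j$, and (\ref{orderbound}) follows.\fin

\head{Proof of Theorem 3.} Take $A=\R^n$ and any small ball $B$. By Proposition 2 and Theorem 1, some $k(u)$ is positive. For each such $u$ put $\alpha(u)=u+\nu(u)$. We claim that
\begin{equation}\label{sym}
\alpha(u)+\alpha(u')\le n+1-k(u)-r(u).
\end{equation}
For $u<1$ this is Theorem 2. For $u=1$, apply Theorem 2 to the germ $f(x)+y^2$ on $\R^{n+1}$ and to the class $1/2$. The expansion of $e^{i\tau y^2}$ has exponents $\frac12+\N$, no logarithms, and coefficients supported at $y=0$. So $k$ and $r$ are unchanged and $\alpha$ increases by $1/2$. This gives (\ref{sym}) again.

Suppose that $\sigma_B>\frac{n-1}2$. The left side of (\ref{sym}) is then an integer greater than $n-1$. Hence, for every class which occurs,
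$$k(u)=1,\qquad r(u)=0,\qquad\alpha(u)+\alpha(u')=n .$$
In particular there are no logarithms, $\alpha(u)$ is the first exponent in its class, and
$$0<\alpha(u)-\tfrac{n-1}2<1 .$$
All the coefficients are supported in the discrete set $\bigcup_u\Sigma(u)$. The real critical points in $B$ lie in $f^{-1}(0)$. By Proposition 2 and Theorem 1, applied at each of them, they belong to this discrete set. So $0$ is an isolated critical point.

By the Corollary to Theorem 1, the finite set
$$\mathcal E=\bigl\{e^{2i\pi(\alpha(u)-(n-1)/2)}:\ k(u)\ge1\bigr\}$$
of roots of unity is stable under the Galois group. It does not contain $1$. Let $h\ge2$ be the largest order of its elements. Then $e^{2i\pi/h}\in\mathcal E$, and no element of $\mathcal E$ has a smaller positive argument. Therefore $\sigma_B=\frac{n-1}2+\frac1h$.

It follows that $\sigma_B\le n/2$ in all cases. As $B$ shrinks, $\sigma_B$ is non-decreasing and stays in a fixed discrete set, so it is eventually equal to $\sigma(f)$. This proves the alternative.

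If $h=2$, then $\mathcal E=\{-1\}$, so all the exponents lie in $\frac n2+\N$ and the first is $\frac n2$. Proposition 3 shows that the critical point is nondegenerate. The converse is the classical stationary phase formula.\fin

\head{Proof of the Corollary.} Theorem 3 says that either $\beta(f)\ge\frac12$ or $\beta(f)=\frac12-\frac1h$, with $h\ge3$ at a degenerate point. The value $\frac12-\frac1h$ is attained by $x_1^h+x_2^2+\dots+x_n^2$.\fin

\section{Appendix}

We prove the Lemma of Section 4. When $g=1$, the module $\mathcal N$ is simply the direct image of the $n$-forms on $X$ with poles along $f^{-1}(0)$. In general we must extend by zero across $Z$, and check that the forms $dz_I$ still give generators.

Let $\mathcal I$ be the direct image in $\C^N$ of the module of $n$-forms on $X^\circ$ with poles along $fg=0$. It is regular holonomic, and it is generated over $\D[1/fg]$ by the $dz_I$. Let $\G\subset\mathcal I[\mu]g^\mu$ be generated over $\D[1/f][\mu]$ by the sections $dz_I\,g^\mu$. Let $t$ be the shift $\mu\mapsto\mu+1$, so that $t\G\subset\G$.

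We claim that $\G$ and $t^k\G$ have the same localization at $\mu=0$, for every $k\ge0$. The argument is that of [K.76]. Take a resolution $\pi:\widetilde X\to X$ which is an isomorphism over $X^\circ$ and on which $fg$ has normal crossings. Let $\widetilde\G$ be the $\D_{\widetilde X}[\mu]$-module generated by $\omega_{\widetilde X}\,g^\mu$. Since $g$ is locally a monomial, there is a polynomial $b$ with strictly negative roots such that $b(\mu)\widetilde\G\subset t\widetilde\G$.

Let $\G'$ be the image of $\mathcal H^0\pi_+\widetilde\G$ in $\mathcal I[\mu]g^\mu$, localized along $f$. It is finitely generated over $\D[1/f][\mu]$, it contains $\G$, and it satisfies $b(\mu)\G'\subset t\G'$. The product $b(\mu)\cdots b(\mu+k-1)$ does not vanish at $0$. So $\G'$ and $t^k\G'$ agree at $\mu=0$. By finite generation, $t^{k_0}\G'\subset\G$ for some $k_0$. The inclusions
$$t^{k+k_0}\G'\subset t^k\G\subset\G\subset\G'$$
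prove the claim.

Put $\mathcal N=\G/\mu\G$, and let $[dz_I]$ be the class of $dz_I\,g^\mu$. By the claim, $\mathcal N=t^k\G/\mu t^k\G$ for every $k$. For large $k$ this is the standard presentation of the extension by zero across $g^{-1}(0)$, here localized along $f$; see [G.86] and [B.B.93]. The Riemann--Hilbert correspondence [K.84] now gives a).

For b), consider the rule
$$dz_I\,g^\mu f^{\lambda-\nu}\longmapsto\Bigl(\varphi\mapsto\int_Ag^\mu f^{\lambda-\nu}\varphi\,dx_I\Bigr).$$
Any relation among the generators is respected on $X^\circ$, where $A$ is a cycle. When $\re\lambda$ and $\re\mu$ are large, the factor $g^\mu f^\lambda$ removes the boundary terms along $fg=0$, so the relation is respected everywhere. By analytic continuation this remains true for $\re\mu>0$. Semi-analytic sets have locally finite volume, so we may let $\mu\to0$ by dominated convergence. Meromorphic continuation in $\lambda$ gives $\Phi$.\fin

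\section*{References}
{\small
\begin{itemize}
\item[] [A.70] Atiyah, M. F. {\it Resolution of singularities and division of distributions.} Comm. Pure Appl. Math. 23 (1970).
\item[] [Ar.73] Arnold, V. I. {\it Remarks on the method of stationary phase and Coxeter numbers.} Uspekhi Mat. Nauk 28, no. 5 (1973).
\item[] [A.G.V.88] Arnold, V. I., Gusein-Zade, S. M. and Varchenko, A. N. {\it Singularities of Differentiable Maps, II.} Birkh\"auser (1988).
\item[] [B.86] Barlet, D. {\it Monodromie et p\^oles du prolongement m\'eromorphe de $\int_X|f|^{2\lambda}\Box$.} Bull. Soc. Math. France 114 (1986).
\item[] [B.99] Barlet, D. {\it Multiple poles at negative integers for $\int_Af^\lambda\Box$ in the case of an almost isolated singularity.} Publ. RIMS 35 (1999).
\item[] [B.02] Barlet, D. {\it Real canonical cycle and asymptotics of oscillating integrals.} Nagoya Math. J. 171 (2003).
\item[] [B.03] Barlet, D. {\it Singularit\'es r\'eelles isol\'ees et d\'eveloppements asymptotiques d'int\'egrales oscillantes.} arXiv:math/0304008.
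\item[] [B.M.02] Barlet, D. and Maire, H.-M. {\it Non trivial simple poles at negative integers and mass concentration at singularity.} Math. Ann. 323 (2002).
\item[] [B.Ma.93] Barlet, D. and Mardhy, A. {\it Un crit\`ere topologique d'existence de p\^oles pour le prolongement analytique de $\int_Af^\lambda\Box$.} Ann. Inst. Fourier 43 (1993).
\item[] [B.B.93] Beilinson, A. and Bernstein, J. {\it A proof of Jantzen conjectures.} Adv. Soviet Math. 16 (1993).
\item[] [D.L.Y.24] Davis, D., L\H{o}rincz, A. C. and Yang, R. {\it Archimedean zeta functions, singularities, and Hodge theory.} arXiv:2412.07849.
\item[] [D.V.22] Davis, D. and Vilonen, K. {\it Mixed Hodge modules and real groups.} arXiv:2202.08797.
\item[] [G.86] Ginsburg, V. {\it Characteristic varieties and vanishing cycles.} Invent. Math. 84 (1986).
\item[] [H\"o.90] H\"ormander, L. {\it The Analysis of Linear Partial Differential Operators, I.} 2nd ed., Springer (1990).
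\item[] [J.91] Jeddi, A. {\it Singularit\'e r\'eelle isol\'ee.} Ann. Inst. Fourier 41 (1991).
\item[] [J.02] Jeddi, A. {\it Preuve d'une conjecture de Palamodov.} Topology 41 (2002).
\item[] [K.76] Kashiwara, M. {\it B-functions and holonomic systems.} Invent. Math. 38 (1976).
\item[] [K.84] Kashiwara, M. {\it The Riemann--Hilbert problem for holonomic systems.} Publ. RIMS 20 (1984).
\item[] [K.S.90] Kashiwara, M. and Schapira, P. {\it Sheaves on Manifolds.} Springer (1990).
\item[] [Ki.S.25] Kim, I.-K. and Saito, M. {\it Subtlety of oscillation indices of oscillatory integrals of real analytic functions.} arXiv:2511.16257.
\item[] [L\^e.77] L\^e D\~ung Tr\'ang. {\it Some remarks on relative monodromy.} In: Real and Complex Singularities (Oslo 1976), Sijthoff and Noordhoff (1977).
\item[] [M.74] Malgrange, B. {\it Int\'egrales asymptotiques et monodromie.} Ann. Sci. ENS (4) 7 (1974).
\item[] [P.86] Palamodov, V. P. {\it Asymptotic expansions of integrals in complex and real regions.} Math. USSR-Sb. 55 (1986).
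\item[] [S.88] Saito, M. {\it Modules de Hodge polarisables.} Publ. RIMS 24 (1988).
\item[] [S.90] Saito, M. {\it Mixed Hodge modules.} Publ. RIMS 26 (1990).
\item[] [Sa.02] Sabbah, C. {\it Vanishing cycles and Hermitian duality.} Proc. Steklov Inst. Math. 238 (2002); arXiv:math/9910156.
\end{itemize}}

\end{document}
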